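\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{fact}[theo]{Fact}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exam}[theo]{Example}
\newtheorem{rema}[theo]{Remark}

\newcommand{\scal}[1]{\langle #1\rangle}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title{Birational equivalence of quadrics over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the birational geometry of smooth quadrics over an arbitrary number field. We prove Totaro's ruledness conjecture for all these quadrics. We also give a positive answer to the quadratic Zariski problem for forms of dimension $N$, except possibly when $3m+3<N<7m/2-1$ for some power of two $m$. The first dimension left open is $52$. The main tool is a birational map which changes the signature of a form at a single real place.
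\end{abstract}

\section{Introduction}

Function fields of quadrics have been central in the theory of quadratic forms since the work of Pfister and Knebusch, see \cite{EKM}. Two smooth quadrics are stably birational exactly when each has a point over the function field of the other, and Chow motives give much information on this relation. Birational equivalence is far less understood. The {\it quadratic Zariski problem} \cite{Ohm} asks whether stably birational quadrics of the same dimension are birational. Totaro's {\it ruledness conjecture} \cite{T1,T3} predicts that an anisotropic quadric with first Witt index $i_1$ is birational to the product of a subquadric with $\PP^{i_1-1}$.

The birational classification is known for forms of dimension at most $7$, by work of Ahmad--Ohm, Roussey and others \cite{AO,Ro}. Ruledness was proved by Knebusch for special Pfister neighbours \cite{Kn}. Totaro constructed birational maps for further neighbours of multiples of Pfister forms, and settled ruledness for forms of odd dimension at most $17$, of even dimension at most $10$, and of dimension $14$ \cite{T3}. He also solved both problems for quasilinear forms in characteristic two \cite{T2}. Borovoi, Semenov and Zhykhovich point out in \cite{BSZ} that the Zariski problem is open even over number fields.

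In this paper we treat number fields. We write $X_q$ for the projective quadric of a nondegenerate form $q$ of dimension at least three.

\begin{theo}\label{ruled}
Let $q$ be an anisotropic form over a number field, with first Witt index $i_1$. Then $X_q$ is birational to $X_{q_0}\times\PP^{i_1-1}$ for every subform $q_0\subset q$ of codimension $i_1-1$.
\end{theo}

\begin{theo}\label{zariski}
Let $q$ and $q'$ be forms of the same dimension $N$ over a number field, such that $X_q$ and $X_{q'}$ are stably birational. Then $X_q$ and $X_{q'}$ are birational in each of the following cases:
\begin{enumerate}
\item[(i)] there is no power of two $m$ with $3m+3<N<7m/2-1$;
\item[(ii)] $q$ is indefinite at no more than two real places;
\item[(iii)] at each real place, $q$ and $q'$ have the same signature up to sign.
\end{enumerate}
\end{theo}

Case (i) puts no condition on the field or on the forms. It covers all $N\le 51$, and at least three quarters of the integers between two consecutive powers of two. Case (ii) solves the problem in all dimensions over number fields with at most three real places. We do not settle the remaining cases, see Remark \ref{gap}.

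Over each completion, the motive of a quadric is a sum of Tate motives and shifted Rost motives. As in \cite{BSZ}, we compare these local decompositions. We record them in a graph, which gives an invariant of stable birational equivalence (Proposition \ref{invariance}). Together with a fibration of Pfister quadrics in linear spaces, this graph yields Theorem \ref{ruled}.

The invariant does not determine the signatures, and the main difficulty in Theorem \ref{zariski} is to change them by birational maps. After adding hyperbolic planes to both forms, this can be done by a very simple transformation. Our key result, Theorem \ref{cancel}, shows that these hyperbolic planes can be cancelled. It holds over any field of characteristic zero.

\tableofcontents

\section{Linear spaces on Pfister quadrics}

In this section we cover a Pfister quadric by maximal linear spaces, with exactly one of them through a general point. We deduce a birational form of Pfister's multiplication, which will be our basic tool.

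\subsection{Conventions}

All fields have characteristic zero and all forms are nondegenerate. We refer to \cite{Lam} for the classical theory. We write $\HH$ for the hyperbolic plane, $nq$ for the orthogonal sum of $n$ copies of $q$ when $n$ is a multiplicity, and $C_q$ for the affine cone over $X_q$. Polar forms satisfy $\scal{x,x}=q(x)$, and we often write $|x|^2$ for $q(x)$. The sign $\sim$ denotes birational equivalence.

The nonzero values of a Pfister form are similarity factors. An anisotropic Pfister form $\pi$ stays anisotropic over $F(X_q)$ if $\dim q>\dim\pi$, by the subform theorem.

The rational points of $SO(q)$ are Zariski dense. Over the algebraic closure, this group is transitive on nondegenerate subspaces of a given dimension. Hence a subform of $q$ can be moved by an isometry into any dense open subset of its Grassmannian. We refer to this as {\it general position}.

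\subsection{Spreads}

\begin{defi}
A {\it spread} of rank $m$ of a form $q$ on $V$ is a rank $m$ subbundle $\cL\subset V\times T$, over a geometrically integral variety $T$, whose projection to $V$ is birational onto $C_q$.
\end{defi}

\begin{prop}\label{spread}
A form similar to a Pfister form of dimension $2m\ge4$ has a spread of rank $m$.
\end{prop}

\begin{proof}
If $m=2$, the quadric is the square of a conic and we take one of its rulings. Otherwise write the form, up to a scalar, as $\pi(x,y)=\pi'(x)+a\pi'(y)$, where $\pi'$ is a Pfister form. By induction $\pi'$ has a spread $\cL$. Let $E=F(t)$, and let $E'=E(\xi)$ with $\xi^2=2t\xi+a$. For vectors $x,y$ over $E$ we have
$$\pi'(x+\xi y)=\pi(x,y)+2\xi\big(\scal{x,y}+t\pi'(y)\big).$$
So the generic fibre of the function $t=-\scal{x,y}/\pi'(y)$ on $C_\pi$ is a dense open subset of the Weil restriction $R_{E'/E}(C_{\pi'})$. The latter is birational to the vector bundle $R_{E'/E}(\cL)$, which has rank $m$ and whose fibres are linear in $(x,y)$. Spreading this bundle out over an open subset of the $t$-line gives a spread of $\pi$.
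\end{proof}

\subsection{A birational family of similitudes}

\begin{prop}\label{simil}
Let $(V,\pi)$ be an anisotropic Pfister form of dimension $m\ge2$ over $F$. There is a closed, geometrically integral subvariety $\cM\subset\operatorname{End}(V)$ with the following properties.
\begin{enumerate}
\item[(i)] For $M\in\cM$ there are scalars $\alpha(M),\beta(M)$ such that $\scal{Mx,x}=\alpha(M)|x|^2$ and $|Mx|^2=\beta(M)|x|^2$ for all $x$.
\item[(ii)] $\cM$ is stable under the maps $M\mapsto aM+b$. A general $M\in\cM$ is diagonalizable over the algebraic closure, with two totally isotropic eigenspaces.
\item[(iii)] The map $\cM\times V\to V\times V$, $(M,x)\mapsto(x,Mx)$, is birational.
\item[(iv)] For any field $E\supset F$ and any $b\in E^\times$, the level set $\cM_b=\{\beta=b\}$ is geometrically irreducible, and birational to the affine quadric $\pi=b$.
\end{enumerate}
\end{prop}

\begin{proof}
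If $m=2$, let a quadratic field act on itself. Suppose $m\ge4$, and let $\cL\to T$ be a spread of $\pi$. Put $E_0=F(\alpha,\beta)$ and $E_1=E_0(\xi)$, where $\xi^2=2\alpha\xi-\beta$. We have
$$|x'-\xi x|^2=\big(|x'|^2-\beta|x|^2\big)-2\xi\big(\scal{x,x'}-\alpha|x|^2\big).$$
As before, $V\times V$ is birational to the total space of the rank $m$ bundle obtained by spreading out $R_{E_1/E_0}(\cL)$. On its fibres, $|x'|^2=\beta|x|^2$ and $\scal{x,x'}=\alpha|x|^2$.

The function field of the base is contained in $F(V\times V)$, so $\pi$ is anisotropic over it. The generic fibre therefore contains no vector $(0,x')\ne0$, and is the graph of an operator $M$. Let $\cM$ be the closure of this family of operators. Then (i) and (iii) hold. Geometrically, the eigenspaces of $M$ are two general fibres of $\cL$, and its eigenvalues are the two roots of $\xi^2-2\alpha\xi+\beta$. These roots vary independently of the two fibres, which gives (ii).

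For general $x_0\in V(F)$, the map $M\mapsto Mx_0$ is birational from $\cM$ to $V$. It commutes with homotheties, so it is an isomorphism between two dense open cones. The homothetic images of any geometric component of $\cM_b$ are dense in $\cM$, so this component meets the open cone. Hence $\cM_b$ is geometrically irreducible and birational to the quadric $\pi=b|x_0|^2$. Since $|x_0|^2$ is a similarity factor, we get (iv).
\end{proof}

\begin{coro}\label{neighbour}
Let $\pi$ be an anisotropic Pfister form of dimension $m\ge2$, and let $\Pi=\pi\otimes\varphi$ with $\dim\varphi\ge2$. There is a variety $T$ such that $X_q\sim T\times\PP^{m-1-j}$ for every subform $q\subset\Pi$ of codimension $j<m$.
\end{coro}

\begin{proof}
Write $\Pi=\sum_{i=0}^na_i\pi(x_i)$. The substitution $x_i=M_ix_1$, for $i\ge2$ and $M_i\in\cM$, is birational. Over the function field of $\cM^{n-1}$ it turns $\Pi$ into a form $a_0\pi(x_0)+a\pi(x_1)$. By Proposition \ref{spread}, $\Pi$ has a spread $\cL\to T$ of rank $m$.

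Let $O\subset C_\Pi\setminus\{0\}$ be a dense open cone over which $\cL\to C_\Pi$ is an isomorphism. Through a point of $O$ there is a subspace of codimension $j$ transverse to the corresponding fibre of $\cL$. This persists under deformation of the subspace. By general position we may assume that the space $V_0$ of $q$ has this property. Then $\PP(\cL\cap V_0)$ is a $\PP^{m-1-j}$-bundle over a dense open subset of $T$, and it has a nonempty open subset in common with $X_q$.
\end{proof}

\section{Cancelling hyperbolic planes}

In this section we construct the birational maps needed for Theorem \ref{zariski}. The base field $F$ is arbitrary.

\subsection{Transpositions}

Let $Z$ and $W$ be nonzero quadratic spaces, $B$ a bilinear form on $Z\times W$, and $c\in F^\times$. We assume that
$$\omega(z,w)=|z|^2+2B(z,w)+c|w|^2$$
is nondegenerate. Exchanging the roles of $Z$ and $W$ gives a form on $W\oplus Z$,
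$$\tilde\omega(\tilde z,\tilde w)=|\tilde z|^2+2B(\tilde w,\tilde z)+c|\tilde w|^2.$$
Since $\tilde\omega(cw,z)=c\,\omega(z,w)$, we have $\tilde\omega\simeq c\,\omega$. Consider the birational map
\begin{equation}\label{transp}
(\tilde z,\tilde w)=(w,\kappa z),\qquad \kappa=|w|^2/|z|^2.
\end{equation}
It satisfies $\tilde\omega(\tilde z,\tilde w)=\kappa\,\omega(z,w)$. The following consequence is a variant of Roussey's transposition \cite{Ro}, see also \cite{T3}.

\begin{lemm}\label{easy}
Let $\Phi\neq0$ be a multiple of a Pfister form containing $Z$ and $W$. Then $X_{\Phi\perp\omega}\sim X_{\Phi\perp c\omega}$.
\end{lemm}

\begin{proof}
Over $F(Z\times W)$, the form $\Phi$ has a similitude of multiplier $\kappa$. Combine it with (\ref{transp}), on the affine chart where a given coordinate of $w$ equals $1$.
\end{proof}

\subsection{The cancellation theorem}\label{seccancel}

Let $(V,\pi)$ be an anisotropic Pfister form, with an orthogonal decomposition $V=U\perp U_1\perp V'$, and let $h=\dim U$. We take
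$$Z=U\perp Z',\qquad W=U\perp W',$$
where $Z',W'$ are nonzero subspaces of $V'$ with $\dim(Z'+W')\ge2$. Let $\iota_1:U\to U_1$ be linear, and put $\iota(u)=u+\iota_1(u)$. We suppose that $\eps=c-1$ is nonzero and that
\begin{equation}\label{BU}
B(u,u')=-c\scal{u,u'}-\tfrac{\eps}{2}\scal{\iota_1u,\iota_1u'}\qquad\text{for }u,u'\in U.
\end{equation}
Finally, let
$$\Phi=\eps\pi\perp\eps\pi\perp\Psi,$$
where $\Psi$ is a multiple, possibly zero, of a Pfister form containing $Z$ and $W$.

By (\ref{BU}), the space $I=\{(u,u,\iota u):u\in U\}$ is totally isotropic for $\omega\perp\eps\pi$. The same holds for $\tilde\omega$. So there are forms $q,\tilde q$ with
$$\Phi\perp\omega\simeq q\perp h\HH,\qquad \Phi\perp c\,\omega\simeq\tilde q\perp h\HH.$$

\begin{theo}\label{cancel}
The quadrics $X_q$ and $X_{\tilde q}$ are birational.
\end{theo}

We will compare both quadrics with an auxiliary variety. For $(z,w)\in Z\times W$, let $z',w'$ be the components in $V'$. Put
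$$p=\scal{z,w},\qquad \Gamma=|z|^2|w|^2-p^2,\qquad \delta=w-z,$$
and let $K$ be the skew operator on $V$ given by
$$Kv=\scal{z,v}w-\scal{w,v}z=\scal{z,v}\delta-\scal{\delta,v}z.$$
Fix a nonzero linear form $\ell$ in $(z',w')$. We work over the open subset of $\{\ell=1\}$ where $\Gamma\ne0$ and $z',w'$ are independent. There $z,w$ span a nondegenerate plane $L$, which meets $\iota(U)$ trivially. We write $v=v_L+v^\perp$ according to $V=L\perp L^\perp$. The operator $K$ vanishes on $L^\perp$, and $K^2=-\Gamma$ on $L$.

Let $y,x\in V$, and let $s$ be a vector in the space of $\Psi$. We define two linear forms in $\xi\in U$:
\begin{align*}
\lambda(\xi)&=\scal{z+cw,\xi}+B(z,\xi)+B(\xi,w)+\eps\scal{y,\iota\xi},\\
\chi(\xi)&=\eps\scal{x^\perp,\iota\xi}+\scal{K(z-cw+\eps y),\xi}+|\delta|^2B(z,\xi)
+\scal{z,\delta}\big(B(z,\xi)-B(\xi,w)\big).
\end{align*}
Note that $\lambda=0$ is the equation of $I^\perp$. Let $Y$ be the variety of all $(z,w,y,x,s)$ such that
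\begin{equation}\label{Y}
\lambda=0,\qquad\chi=0,\qquad \omega(z,w)+\eps|y|^2+\eps\frac{|x|^2}{\Gamma}+\Psi(s)=0.
\end{equation}

\begin{lemm}\label{integral}
The variety $Y$ is integral, and $\dim Y=\dim X_q$.
\end{lemm}

\begin{proof}
The equation $\lambda=0$ imposes $h$ independent affine conditions on $y$. Since $L\cap\iota(U)=0$, the equation $\chi=0$ imposes $h$ independent affine conditions on $x$. They define an affine bundle over the space of $(z,w)$, stable under translation of $x$ by $L$. The last equation of (\ref{Y}) vanishes on no fibre, because $L$ is nondegenerate. It is irreducible on the generic fibre, because the generic plane $L$ is anisotropic. The dimension follows by counting equations.
\end{proof}

Let $\tilde Y$ be the variety attached in the same way to $\tilde\omega$. We choose $\ell$ to depend on $w'$ only, and use the same linear form in $\tilde z'$ for $\tilde Y$.

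\begin{lemm}\label{symmetry}
The varieties $Y$ and $\tilde Y$ are birational.
\end{lemm}

\begin{proof}
We complete (\ref{transp}) by a similitude $s\mapsto\tilde s$ of multiplier $\kappa$, and by
$$\tilde y=\frac{py+Ky+x^\perp}{|z|^2},\qquad
\tilde x=\kappa\,\frac{(p+K)x_L+\Gamma y^\perp-px^\perp}{|z|^2}.$$
The plane $L$ is unchanged, and $\tilde p=\kappa p$, $\tilde K=-\kappa K$, $\tilde\Gamma=\kappa^2\Gamma$. Using $p^2+\Gamma=|z|^2|w|^2$, separately on $L$ and on $L^\perp$, we find
$$|\tilde y|^2+|\tilde x|^2/\tilde\Gamma=\kappa\big(|y|^2+|x|^2/\Gamma\big).$$
So the map is linear and invertible in $(y,x,s)$, and it multiplies the last equation of (\ref{Y}) by $\kappa$.

Next we have
$$\tilde\lambda(\xi)=\scal{w+c\kappa z,\xi}+B(\xi,w)+\kappa B(z,\xi)+\eps\scal{\tilde y,\iota\xi}.$$
Observe that $Kz=|z|^2w-pz$, that $Kw=pw-|w|^2z$, and that $Ky$ is orthogonal to $U_1$. Moreover $|w|^2-p=|\delta|^2+\scal{z,\delta}$ and $|z|^2-p=-\scal{z,\delta}$. These formulas give
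$$|z|^2\tilde\lambda-p\lambda=\chi.$$
Thus the first two equations of $Y$ are equivalent to $\lambda=\tilde\lambda=0$. Applying our formulas a second time sends $(\tilde z,\tilde w,\tilde y)$ to $\kappa(z,w,y)$. Hence the first two equations of $\tilde Y$ are equivalent to $\tilde\lambda=\kappa\lambda=0$. The generic fibres of $Y$ and $\tilde Y$ over $(z,w)$ are therefore isomorphic.
\end{proof}

The next lemma applies to $\tilde Y$ as well, so it finishes the proof of Theorem \ref{cancel}.

\begin{lemm}
The varieties $Y$ and $X_q$ are birational.
\end{lemm}

\begin{proof}
Let $g$ be the form induced by $\omega\perp\eps\pi$ on $I^\perp/I$, so that $q=g\perp\eps\pi\perp\Psi$. Let $E$ be the function field of the hyperplane $\ell=1$ in the space of $g\perp\Psi$. The vectors $z',w',\delta$ are invariant under translation by $I$, hence are defined over $E$. Put
$$b=-\frac{g+\Psi(s)}{\eps|\delta|^2}\in E^\times.$$
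Since $|\delta|^2$ is a similarity factor of $\pi_E$, Proposition \ref{simil} (iv) gives $F(X_q)\simeq E(\cM_b)$.

The points $(z,w,y)\in I^\perp$ above our generic point form an affine space under $I$. We choose an origin and denote by $u\in U$ the coordinate on this space. The operator $K$ and the vector $\zeta=K\delta$ are affine functions of $u$. We have $\scal{\zeta,\delta}=0$ and $|\zeta|^2=\Gamma|\delta|^2$. The last equation of (\ref{Y}) becomes $|x|^2=b|\zeta|^2$. We satisfy it by taking
$$x=M\zeta,\qquad M\in\cM_b.$$

\smallskip
We claim that $\chi=0$ is then a system of affine equations in $u$. First,
$$x^\perp=M\zeta-\alpha(M)\zeta-\frac{\scal{M\zeta,\delta}}{|\delta|^2}\,\delta$$
is affine in $u$. Second, translation by $u$ changes $n=z-cw+\eps y$ by $\eps\iota_1u$, which is killed by $K$. So $Kn$ is affine in $u$. Finally $B(z,\xi)-B(\xi,w)$ does not depend on $u$, because $B$ is symmetric on $U$. This proves the claim.

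Let $\Delta(M)$ be the determinant of the system. Over the algebraic closure, $\cM_b$ contains a scalar operator. For this operator $x^\perp=0$, and the linear part of the system is the bilinear form
$$\scal{u,n}\scal{\delta,\xi}-\scal{\delta,n}\scal{u,\xi}+|\delta|^2B(u,\xi)
+\scal{u,\delta}\big(B(z,\xi)-B(\xi,w)\big).$$
Adding $y_0\in V'$ to $y$ preserves $I^\perp$ and $\ell$, and adds $-\eps\scal{w'-z',y_0}\scal{u,\xi}$ to this bilinear form. Its determinant is therefore nonzero in $E$. As $\cM_b$ is geometrically irreducible, $\Delta(M)\ne0$ for general $M$.

Thus the system has a unique solution $u(M)$, defined over $E(\cM_b)\simeq F(X_q)$. The form $\pi$ is anisotropic over this field, since $\dim q>\dim\pi$. The vectors $z,w$ are independent, so $\Gamma\neq0$ at $u(M)$. Write $\zeta(M)$ for the value of $\zeta$ at $u(M)$. We have obtained a rational map
\begin{equation}\label{map}
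X_q\dashrightarrow Y,\qquad M\mapsto\big(u(M),M\zeta(M)\big).
\end{equation}

\smallskip
It remains to recover $M$ from $(\zeta,M\zeta)$. Let $\Omega\subset\cM\times V$ be the largest open subset on which the map of Proposition \ref{simil} (iii) is an open immersion. It is stable under homotheties of each factor. So for general $M\in\cM_b$, its fibre $\Omega_M$ is a dense open cone in $V$. The system above also makes sense for the conjugates $M^\gamma=\gamma M\gamma^{-1}$, $\gamma\in SO(V)$. Consider the open subset of $SO(V)\times\cM_b$ defined by
$$\Delta(M^\gamma)\ne0,\qquad|\zeta(M^\gamma)|^2\ne0,\qquad\gamma^{-1}\zeta(M^\gamma)\in\Omega_M.$$
It is not empty. Indeed, over the algebraic closure the centralizer of a general $M$ is the linear group of one of its eigenspaces. This group is transitive on the vectors of given nonzero norm, so it moves $\zeta(M)$ into $\Omega_M$.

Choose $\gamma\in SO(V)(E)$ in the projection of this open subset, and replace $\cM_E$ by its conjugate under $\gamma$. Then (\ref{map}) is birational onto its image. By Lemma \ref{integral}, this image is dense in $Y$.
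\end{proof}

We will also need a variant in which $\pi$ is only defined over a function field.

\begin{coro}\label{variant}
Let $\theta=U\perp\theta'$ be a Pfister form and $f\in F^\times$. Let $Z=U\perp Z'$ and $W=U\perp W'$, where
$$0\ne W'\subset\theta',\qquad Z'\subset\theta'\perp f\theta\perp f\theta,\qquad\dim Z'>\dim\theta'.$$
Assume (\ref{BU}) with $\iota_1=0$, and define $q,\tilde q$ as above from $\Phi=\eps\,\theta\otimes\scal{1,1,f,f}$. If $\Phi$ and $q$ are anisotropic, then $X_q\sim X_{\tilde q}$.
\end{coro}

\begin{proof}
Both quadrics project to $\PP(Z')$. Their generic fibres are defined by the same data, with $Z'$ replaced by its generic line. The corresponding restriction of $\omega$ is nondegenerate, since the generic fibre of $X_q$ is anisotropic.

Write a generator of this line as $z_1+z_2$, with $z_1$ in $\theta'$ and $z_2$ in $f\theta\perp f\theta$. Then $d=|z_2|^2$ is nonzero, and $d/f$ is a similarity factor of $\theta\perp\theta$. So $\Phi\simeq\eps\pi\perp\eps\pi$, where $\pi=\theta\perp d\theta$. The space $V'=\theta'\perp d\theta$ contains $W'$, and contains a vector of norm $|z_1|^2+d$ outside $W'$. Theorem \ref{cancel} applies to the generic fibres.
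\end{proof}

\subsection{Diagonal forms}\label{diagonal}

In our applications $U=h\scal1$, and $\iota_1$ maps the standard basis to pairwise orthogonal vectors, of norms $\eta_1,\dots,\eta_h$. We let
$$D=\scal{D_1,\dots,D_h},\qquad D_i=c-(c+\eps\eta_i/2)^2,$$
and we assume that $D_i\ne0$. The restriction of $\omega$ to $U\oplus U$ is
$$\omega_U\simeq h\scal1\perp D\simeq c\big(h\scal1\perp D\big).$$
Define a form $A$, of the same dimension as $\Phi$, by
\begin{equation}\label{A}
\Phi\perp h\scal1\perp D\simeq A\perp h\HH.
\end{equation}
We include the situation of Lemma \ref{easy}, by allowing $h=0$ and $A=\Phi$.

\begin{lemm}\label{recognize}
Let $\psi$ be a form of dimension $\dim Z'+\dim W'$, such that $Z'$ is a subform of $D\perp\psi$ and $W'$ is a subform of $D\perp c\psi$. Then the form (\ref{BU}) extends to $Z\times W$ in such a way that
$$q\simeq A\perp\psi,\qquad\tilde q\simeq A\perp c\psi.$$
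\end{lemm}

\begin{proof}
In $\omega_U\perp\psi$, the two copies of $U$ have orthogonal complements $D\perp\psi$ and $cD\perp\psi$. Embed $Z'$ in the first and $cW'$ in the second. By general position, we may assume that their projections to the space of $\psi$ are complementary. Then $\omega_U\perp\psi$ is the direct sum of two subspaces isometric to $Z$ and $cW$, and we take it for $\omega$.
\end{proof}

\section{Local Witt indices and ruledness}

From now on $k$ is a number field, and $q$ is an anisotropic form of dimension $N\ge3$ over $k$. In this section we attach a graph to $q$ and prove Theorem \ref{ruled}.

For a place $v$, let $d_v=d_v(q)$ be the dimension of the anisotropic part of $q$ over $k_v$. Thus $d_v\equiv N \pmod 2$. We have $d_v=|\sgn_vq|$ if $v$ is real, and $d_v\le4$ otherwise. By the Hasse--Minkowski theorem, $d_v=N$ for some $v$.

Two forms $\alpha,\beta$ have a common subform of dimension $j\le\min(\dim\alpha,\dim\beta)$ if and only if $\alpha\perp-\beta$ has Witt index at least $j$. This can be checked place by place. At the non-real places it is automatic when
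\begin{equation}\label{finite}
\dim\alpha+\dim\beta-2j\ge3.
\end{equation}
Recall also that forms in $I^3(k)$ are hyperbolic at all non-real places.

\subsection{The graph of a form}

For a power of two $M$, we write $\|d\|_M$ for the distance from $d$ to $M\ZZ$.

\begin{defi}
The {\it vertices} are the positive integers $e\equiv N-1\pmod2$. Given a vertex $e$, let $m$ be the power of two with $m\le e<2m$, and put $\bar e=2m-e$. A place $v$ {\it links} $e$ and $\bar e$ if $e<\|d_v\|_{4m}$. We denote by $S=S(q)$ the connected component of $N-1$ in the graph formed by all the links, and we put $r=\min S$.
\end{defi}

Over the algebraic closure, the Chow motive of $X_q$ is the sum of the Tate motives $\ZZ(i)$ and $\ZZ(N-2-i)$, for $0\le i\le(N-2)/2$. We label them by $N-1-2i$ and $-(N-1-2i)$ respectively, the two middle ones being distinguished as in \cite{V2}. The indecomposable summands of the motive over $k$ define a partition of the labels. Two labels in the same part are said to be {\it connected}. The summand containing $N-1$ is the {\it upper motive}. We use the following results of Rost and Vishik.

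\begin{fact}\label{motives}
\begin{enumerate}
\item[(i)] The Krull--Schmidt theorem holds for summands of motives of quadrics. Labels which are connected over an extension are connected over $k$ \cite{V1,V2}.
\item[(ii)] Stably birational anisotropic quadrics have isomorphic upper motives. The highest Tate motive in the upper motive of $X_q$ is $\ZZ(N-1-i_1)$ \cite[\S4]{V1}.
\item[(iii)] Over $k_v$, the indecomposable summands which are not Tate motives have rank two. Their labels are $\{e,-\bar e\}$ and $\{-e,\bar e\}$, where $v$ links $e$ and $\bar e$.
\end{enumerate}
\end{fact}

Statement (iii) is Rost's decomposition of the motive of an excellent quadric \cite[\S7]{KM}, written with our labels. It applies because all forms over $k_v$ are excellent, see \cite[\S2]{BSZ}.

\begin{prop}\label{invariance}
Let $q'$ have dimension $N$, with $X_{q'}$ stably birational to $X_q$. Then $S(q')=S(q)$. Moreover, a link with one end in $S$ is present at $v$ for $q$ if and only if it is present at $v$ for $q'$.
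\end{prop}

\begin{proof}
Let $\Sigma$ be the set of absolute values of the labels of the common upper motive. Suppose that $v$ links $e$ and $\bar e$ for $q$, and that one of them is in $\Sigma$. By Krull--Schmidt, the upper motive has over $k_v$ an indecomposable summand of rank two, whose labels have absolute values $e$ and $\bar e$. So both vertices are in $\Sigma$, and $v$ links them for $q'$. Since $N-1\in\Sigma$, we conclude by symmetry.
\end{proof}

We denote by $\nu$ the least power of two with $\nu\ge r$.

\begin{lemm}\label{root}
We have $\|N-1\|_M\in S$ for every power of two $M\ge2\nu$. Moreover $\|d_v\|_{2\nu}\le r-1$ for all $v$, and $N\equiv1-r\pmod{2\nu}$.
\end{lemm}

\begin{proof}
A vertex is linked to at most one smaller vertex. So the path from $N-1$ to $r$ is obtained by iterating $e\mapsto\bar e$. Its vertices are the numbers $\|N-1\|_M$ for $M\ge2\nu$, and $r=\|N-1\|_{2\nu}$. If $r=\nu$, the bound on $\|d_v\|_{2\nu}$ follows from parity. If $r<\nu$, it says that $r$ is not linked to $\bar r$. Applying it to a place with $d_v=N$ gives the congruence.
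\end{proof}

\begin{lemm}\label{embed}
Let $m\ge4$ be a power of two and $0\le j<m$. Suppose that $2m$ divides $N+j$, and that $\|d_v\|_{2m}\le j$ for all $v$. Then $q$ is a subform of codimension $j$ of a multiple $\Pi\in I^3(k)$ of the Pfister form $m\scal1$. At each real place, $\sgn_v\Pi$ is the multiple of $2m$ nearest to $\sgn_vq$.
\end{lemm}

\begin{proof}
By weak approximation there is a multiple $\Pi$ of $m\scal1$ of dimension $N+j$ with these signatures. It lies in $I^3(k)$. At every place, the anisotropic part of $\Pi\perp-q$ has dimension at most $j$. Hence $q\subset\Pi$.
\end{proof}

\subsection{Proof of the ruledness theorem}

Suppose first that $r$ is linked to itself. Then $N-1$ is connected to $-(N-1)$, so $i_1=1$ by Fact \ref{motives}, and there is nothing to prove.

Otherwise, let $M=2m$ be the largest power of two such that $\|d_v\|_M\le r-1$ for all $v$. Since $r$ is not linked to $\bar r$, we have $m>r$. As $\|N-1\|_M\ge r$ and $\|N\|_M\le r-1$, we get $N\equiv1-r\pmod M$.

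We claim that $q$ has codimension $r-1$ in a multiple of an anisotropic Pfister form of dimension $m$. If $m\ge4$, this is Lemma \ref{embed}. If $m=2$, then $r=1$ and all the $d_v$ are divisible by $4$. Choose a totally imaginary quadratic extension of $k$ in which the finitely many finite places with $d_v=4$ do not split. Over this extension $q$ is hyperbolic at every place, hence hyperbolic. So $q$ is a multiple of its norm form, and the claim follows.

By Corollary \ref{neighbour}, $X_q\sim X_{q_0}\times\PP^{m-r}$ for every subform $q_0$ of codimension $m-r$. Then $X_q$ and $X_{q_0}$ have the same upper motive, so Fact \ref{motives} (ii) gives $i_1-1\ge m-r$.

We prove the opposite inequality. For a vertex $e\equiv\pm r\pmod M$, let $e^*$ be its mirror image in the interval between two consecutive multiples of $M$ which contains it. By maximality of $M$, some place has $\|d_v\|_{2M}\ge M-r+1$. It links $M-r$ and $r$. Thus $e$ is connected to $-e^*$ when $e<M$.

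If $e>M$, a place links $e$ and $\bar e$ if and only if it links $e^*$ and $(\bar e)^*$, because every $d_v$ is within $r-1$ of a multiple of $M$. Going up the path from $r$ to $N-1$, we deduce that $N-1$ is connected to $-(N-1)^*$. Now $(N-1)^*=N-1-2(m-r)$. So the upper motive contains $\ZZ(N-2-m+r)$, and $i_1-1\le m-r$. This proves Theorem \ref{ruled}.\qed

\section{The quadratic Zariski problem over number fields}

In this section we use Theorem \ref{cancel} to move one signature across an interval which does not meet $S$. It turns out that these moves, together with Corollary \ref{neighbour}, suffice to prove Theorem \ref{zariski}.

\subsection{Changing one signature}

Let $m\ge4$ be a power of two, and suppose that
$$N=am+t,\qquad a\ge1\text{ odd},\qquad t_0\ge1,\qquad t_0+2\le t\le2m-t_0,\qquad t\equiv t_0\pmod2.$$
We put $t_\pm=(t\pm t_0)/2$, so that $t_+>t_-\ge1$.

\begin{prop}\label{move}
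Assume that $\|d_v\|_{2m}\le m-t_0$ for all $v$. Let $v_0$ be a real place with $d_{v_0}=bm\pm t_0$, where $b$ is odd and $1\le b\le a$. If $a=3$ and $3<t<m/2-1$, assume also that $q$ is indefinite at no more than two real places.

Then there is a form $q_1$ of dimension $N$ such that $X_{q_1}\sim X_q$, $d_{v_0}(q_1)=bm\mp t_0$, and $d_v(q_1)=d_v(q)$ at all other real places.
\end{prop}

\begin{exam}
Suppose that $k$ has three real places, and that $q$ has dimension $30$ and signatures $(30,16,4)$. Then $S=\{1,3,13,15,17,19,29\}$ and $i_1=1$. With $m=8$, $t=6$ and $t_0=4$, the proposition gives a form with signatures $(30,16,12)$ whose quadric is birational to $X_q$. The two forms are not similar.
\end{exam}

\begin{proof}[Proof of Proposition \ref{move}]
We first describe the common part of the argument. All choices at the real places will be realized by weak approximation.

We choose $c$ negative at $v_0$ and positive at the other real places. We will choose data as in subsection \ref{diagonal}, with $\dim\Phi=am$ and $\sgn_{v_0}\Phi=-bm$. For some $l\le h$ and $f\in k^\times$, we take $\eta_i=fx_i^2\neq0$ for $i\le l$ and $\eta_i=0$ for $i>l$. Let $j_v$ be the positive index of $D$ at a real place $v$. By (\ref{A}),
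$$\sgn_vA=\sgn_v\Phi+2j_v.$$
At $v_0$ we have $\eps<0$ and $j_{v_0}=0$. At $v\ne v_0$ the sign of $\eps$ is free. The formula for $D_i$ shows that, by choosing the $x_i$, we can obtain the following values:
$$\begin{array}{c|c}
\text{signs at }v&\text{available values of }j_v\\ \hline
\eps<0&h-l\le j_v\le h\\
\eps>0,\ f>0&j_v=0\\
\eps>0,\ f<0&0\le j_v\le l
\end{array}$$

Scaling $q$, we can prescribe the sign of each $\sgn_vq$. We take $\sgn_{v_0}q=-d_{v_0}$. For $v\ne v_0$, define $P_v$ by
$$\sgn_vq=\sgn_v\Phi+2P_v-t.$$
We will arrange that $j_v\le P_v\le j_v+t$. Then $A$ is a subform of $q$ at all real places, hence over $k$, because its codimension is $t\ge3$. Write $q$ as $A\perp\psi$ or as $A\perp c\psi$, in such a way that $\sgn_{v_0}\psi=t_0$. Let $q_1$ be the other of these two forms. It has the required signatures.

At $v\neq v_0$, the forms $D\perp\psi$ and $D\perp c\psi$ have dimension $h+t$ and positive index $P_v$. At $v_0$, their positive indices are $t_+$ and $t_-$. By Lemma \ref{recognize}, it remains to find subforms $Z'$ and $W'$ of them, of dimensions $t_+$ and $t_-$, which also embed in a prescribed form. We call the latter the {\it host}. The host will be positive definite at $v_0$. At any other real place where it is positive definite, the condition is $P_v\ge t_+$.

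\medskip\noindent
{\it Case 1: $t\ge m-1$.} We use Lemma \ref{easy}, with host $m\scal1$ and $\Phi$ a multiple of it. At a real place, the distance from $d_v$ to $\{m,3m,\dots,am\}$ lies between $t_0$ and $t$. So we can arrange $t_+\le P_v\le t$. At a non-real place, $\psi\perp m\scal{-1}$ is Witt equivalent to $q$ or to $cq$. Its anisotropic part has dimension $d_v\le m-t_0=t+m-2t_+$, so $Z'$ exists. The existence of $W'$ follows from (\ref{finite}).

\medskip
From now on $t\le m-2$, so $m\ge8$. Inequality (\ref{finite}) will hold for both $Z'$ and $W'$, and only the real places will matter. At each of them we can choose the sign of $q$ so that $\sgn_vq=b_vm+\rho_v$, with $b_v\equiv a\pmod2$, $|b_v|\le a$, and
$$(\alpha)\quad t_0\le\rho_v\le t,\qquad\text{or}\qquad(\beta)\quad t<\rho_v<2m-t\ \text{ and }\ \sgn_vq\le0.$$
In case $(\beta)$ we have $b_v<0$. In the next two cases, $\Phi$ is a sum of $a$ forms similar to $m\scal1$, which we call blocks. We take $\sgn_v\Phi=b_vm$, so that $P_v=(\rho_v+t)/2\ge t_+$.

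\medskip\noindent
{\it Case 2: $a\ge5$.} We use Theorem \ref{cancel}, with
$$\pi=m\scal{1,f},\qquad h=l=m-t,\qquad\text{host }t\scal1,$$
and $\Psi$ a multiple of $m\scal1$. If at least four blocks are negative at $v$, take $\eps<0$ and $f>0$. If two or three are negative, take $\eps<0$ and $f<0$. These two situations cover $v_0$ and all places of type $(\beta)$. All values of $j_v$ are available in them, and $P_v\le m=h+t$. At the remaining places take $\eps>0$ and $f>0$; there $P_v\le t$. In each situation $\Psi$ can be chosen to give $\Phi$ the required signature. For $Z'$, the left hand side of (\ref{finite}) is $h+2t_-\ge3$.

Note that this argument does not need $a$ to be odd. It only uses that $3\le t\le m-2$, that $b\equiv a\pmod2$, and that at real places $d_v$ is at distance at least $t_0$ from $(a+2\ZZ)m$.

\medskip\noindent
{\it Case 3: $a=3$.} Suppose first that no real place has $m+t<d_v<2m-t$. By parity, this is automatic if $t\ge m/2-1$. We use Theorem \ref{cancel}, with $f=1$ and
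$$\pi=m\scal1,\qquad h=\min(m/2,m-t),\qquad l=\max(0,h-t_+).$$
The host is $V'=(m-h-l)\scal1$, which has dimension at least $t_+$.

Where two blocks are positive, the type is $(\alpha)$ and we take $\eps>0$. Where two blocks are negative, we take $\eps<0$. In type $(\beta)$ we have $\rho_v\le m$ if $b_v=-1$, and $\rho_v\le m+t$ if $b_v=-3$, by our assumption. So $h-l\le t_+\le P_v\le h+t$, and a suitable $j_v$ is available. For $Z'$, the left hand side of (\ref{finite}) is $m-l-t_0\ge3$.

Suppose now that some real place has $m+t<d_v<2m-t$. Then $t\le m/2-2$. By hypothesis, either $t=3$ and $t_0=1$, or this place and $v_0$ are the only indefinite ones. In both cases $\|d_v\|_m\ge t_0$ at all real places. So the argument of Case 2 applies, with $(m,a,b)$ replaced by $(m/2,6,2b)$.

\medskip\noindent
{\it Case 4: $a=1$ and $t\ge m/2-1$.} We use Lemma \ref{easy}. The host is $(m/2)\scal{1,f}$ and $\Phi$ is similar to it, where $f$ is negative exactly at the real places with $d_v<m-t$. The places where $f>0$ have type $(\alpha)$.

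Where $f<0$ we have $d_v\le t$ by parity, and we take $P_v=(t+d_v)/2\le t$. Since $d_v\le m-t_0$, we get $P_v\le m/2+t_-$. So $\psi$ and the hyperbolic host have a common subform of dimension
$$\min(P_v,m/2)+t-P_v\ge t_+.$$
For $Z'$, the left hand side of (\ref{finite}) is $m-t_0\ge4$.

\medskip\noindent
{\it Case 5: $a=1$ and $t\le m/2-2$.} Let $\mu=m/4\ge4$, $\theta=\mu\scal1$, and
$$\Phi=\eps\,\theta\otimes\scal{1,1,f,f},\qquad h=\min(\mu,2\mu-t_+),\qquad l=\max(0,\mu-t_+).$$
Note that $h\ge3$, $h-l\le t_+$ and $h+l=2\mu-t_+$. We distinguish three kinds of real places $v\neq v_0$.
\begin{itemize}
\item If $d_v>m$, take $\eps>0$, $f>0$ and $\sgn_vq=d_v$. Then $t_+\le P_v\le t$.
\item If $m-t-2h\le d_v<m$, take $\eps<0$, $f>0$ and $\sgn_vq=-d_v$. Then $t_+\le P_v\le h+t$.
\item If $d_v<m-t-2h=\max(2\mu-t,t_0)$, take $\eps>0$ and $f<0$. Then $\Phi$ is hyperbolic at $v$.
\end{itemize}
At $v_0$ we take $f>0$. Only the third kind needs an argument.

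Suppose that $t_0\le\mu$. We use Theorem \ref{cancel}, with $\pi=\theta\perp f\theta$. The host is
$$V'=(\mu-h)\scal1\perp(\mu-l)\scal f,$$
of dimension $t_+$. At a place of the third kind we have $d_v\le2\mu-t_0$, and we take $P_v=(t+d_v)/2$. Then
$$\mu-h\le t/2\le P_v\le\mu+t_-\le l+t.$$
So a suitable $j_v$ is available. Moreover $h+t-P_v\ge\mu-l$, so $V'$ embeds in $D\perp\psi$ at $v$. For $Z'$, the left hand side of (\ref{finite}) is $h+t_-\ge3$.

Suppose finally that $t_0>\mu$. Then $l=0$, and we use Corollary \ref{variant}. The host of $W'$ is $\theta'=(t_+-\mu)\scal1$, which has dimension at least $t_-$. The host of $Z'$ is $\theta'\perp2\mu\scal f$. At a place of the third kind we have $d_v<t_0$, and we take $P_v=(t-d_v)/2$. Then $t_-\le P_v\le t/2<\mu$, so $W'$ exists at $v$. The form $D\perp\psi$ and the host of $Z'$ have at $v$ a common subform of dimension
$$\min(P_v,t_+-\mu)+(2\mu+t_--P_v)\ge t_+.$$
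Inequality (\ref{finite}) holds for both $Z'$ and $W'$, since $h\ge3$.

\medskip
In all cases, $\Phi$ is definite at a real place where $q$ is definite. Such a place exists because $N\ge5$. So the anisotropy assumptions of Theorem \ref{cancel} and Corollary \ref{variant} are satisfied, and $X_q\sim X_{q_1}$.
\end{proof}

\subsection{Forms with the same signatures}

We turn to Theorem \ref{zariski}. If one of the two quadrics has a rational point, both are rational. So we assume that $q$ and $q'$ are anisotropic. By Proposition \ref{invariance}, they have the same $S$, $r$ and $\nu$. We write $d'_v=d_v(q')$.

\begin{lemm}\label{small}
Suppose that $r\le2$. Then $\|d_v\|_8=\|d'_v\|_8$ at every place. If this number is at least $2$, then $\|d_v\|_8-1\in S$.
\end{lemm}

\begin{proof}
If $r=1$, then $\|d_v\|_8\in\{0,2,4\}$. It equals $2$ exactly when $v$ links $1$ to itself, and $4$ exactly when $v$ links $3$ and $1$. If $r=2$, then $\|d_v\|_8\in\{1,3\}$, and it equals $3$ exactly when $v$ links $2$ to itself. Now apply Proposition \ref{invariance}.
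\end{proof}

We can now prove case (iii) of the theorem. Suppose that $d_v=d'_v$ at all real places.

If $r\le2$, then $d_v=d'_v$ at all places by Lemma \ref{small}. When $N$ is even, the signed discriminants of $q$ and $q'$ are then squares at the same places, so they agree by Chebotarev's theorem. By the local classification of forms, $q$ and $q'$ are similar over every completion. By a theorem of Ono \cite{Ono}, forms which are everywhere locally similar are similar over $k$.

If $r\ge3$, scale $q'$ so that the signatures agree. By Lemmas \ref{root} and \ref{embed}, $q$ and $q'$ have codimension $r-1<\nu$ in two multiples of $\nu\scal1$. These multiples lie in $I^3(k)$ and have the same dimension and signatures, so they are isometric. Corollary \ref{neighbour} gives $X_q\sim X_{q'}$.

\subsection{Matching the signatures}

Assume (i) or (ii). We will replace $q$ and $q'$ by forms with birational quadrics until we reach case (iii). This changes neither $S$ nor the set of indefinite real places. For a power of two $M$, consider the following statement.

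\begin{quote}
$H(M)$: at every real place, $\|d_v\|_M=\|d'_v\|_M$. Moreover, if two real places satisfy $\|d_v\|_M<\|d_w\|_M$, then some element of $S$ lies between these two numbers.
\end{quote}

If $r\le2$, then $H(8)$ holds by Lemma \ref{small}. Suppose that $r\ge3$, and let $\Pi\supset q$ be the multiple of $\nu\scal1$ given by Lemma \ref{embed}. By Corollary \ref{neighbour}, we may replace $q$ by the orthogonal complement in $\Pi$ of a form similar to $(r-1)\scal1$. We do the same for $q'$. Then $\|d_v\|_{2\nu}=\|d'_v\|_{2\nu}=r-1$ at all real places, so $H(2\nu)$ holds.

For $M\ge2N$, the statement $H(M)$ implies (iii). So the next lemma finishes the proof of Theorem \ref{zariski}.

\begin{lemm}
Let $M=2m\ge\max(8,2\nu)$, and suppose that $H(M)$ holds after the normalization above. Then $H(2M)$ can be achieved without changing the numbers $\|d_v\|_M$ at real places.
\end{lemm}

\begin{proof}
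Write $x_v=\|d_v\|_M$, $y_v=\|d_v\|_{2M}$ and $y'_v=\|d'_v\|_{2M}$. At a real place, $y_v$ and $y'_v$ belong to $\{x_v,M-x_v\}$. Call a real place {\it loose} if $x_v<m$ and $S$ does not meet $(x_v,m]$.

Let $v$ be loose. By $H(M)$ we have $x_w\le x_v$ for all real $w$. This also holds for non-real $w$. Indeed, if $r\le2$ it follows from Lemma \ref{small}, and if $r\ge3$ we have $d_w\le r-1\le x_v$. So $x_v$ equals $g=\max_wx_w$. Put $t_0=m-g$. Since $\|N-1\|_M\in S$, we have $\|N-1\|_M<g$. This means that $N=am+t$, with $a$ odd and $t_0+2\le t\le2m-t_0$.

Let $y=\|N\|_{2M}$ if $N\equiv g\pmod M$, and $y=g$ otherwise. We arrange that $y_v=y$ at every loose place. Suppose that $y_v\ne y$, and write $d_v=bm\pm t_0$ with $b$ odd. We claim that $bm+t_0\le N$. This is clear for the plus sign. For the minus sign, $d_v\equiv g\pmod M$, so $d_v\neq N$ by the choice of $y$. Since $N-1$ does not lie between $bm-t_0$ and $bm+t_0$, the claim follows.

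In particular $1\le b\le a$. Proposition \ref{move} applies, its additional hypothesis being ensured by (i) or (ii). It preserves $x_v$ and replaces $y_v$ by $M-y_v=y$. We proceed in this way for all loose places and for both forms. Then $y_v=y'_v=y$ at every loose place.

\smallskip
Let us check $H(2M)$. Suppose that $y_v\ne y'_v$ at a real place. Then $x_v<m$ and $v$ is not loose, so there is $e\in S$ with $x_v<e\le m$. The place $v$ links $M-e$ and $e$ for exactly one of the two forms. This contradicts Proposition \ref{invariance}.

Now let $v,w$ be real places with $y_v<y_w$. If $y_w\le m$, we apply $H(M)$. If $y_v\ge m$, then $H(M)$ gives $e\in S$ with $x_w<e<x_v$. The place $w$ links $M-e$ and $e$, so $M-e$ is an element of $S$ between $y_v$ and $y_w$.

Finally, suppose that $y_v<m<y_w$. The two places are not both loose. If $v$ is not loose, $S$ meets $(y_v,m]$. If $w$ is not loose, there is $e\in S$ with $x_w<e\le m$, and then $M-e$ is an element of $S$ in $[m,y_w)$.
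\end{proof}

\begin{rema}\label{gap}
The restriction on $N$ in Theorem \ref{zariski} comes only from Case 3 of Proposition \ref{move}. When $N=3m+t$ with $3<t<m/2-1$, one real place may satisfy $m+t<d_v<2m-t$ while another satisfies $\|d_w\|_m<t_0$. Neither of the two constructions of Case 3 applies then. We do not know whether the proposition holds in this situation. A positive answer would solve the quadratic Zariski problem over all number fields.
\end{rema}

\begin{thebibliography}{EKM}

\bibitem[AO]{AO} H. Ahmad, J. Ohm, {\it Function fields of Pfister neighbors}, J. Algebra {\bf 178} (1995), 653--664.

\bibitem[BSZ]{BSZ} M. Borovoi, N. Semenov, M. Zhykhovich, {\it Hasse principle for Rost motives}, arXiv:1711.04356.

\bibitem[EKM]{EKM} R. Elman, N. Karpenko, A. Merkurjev, {\it The algebraic and geometric theory of quadratic forms}, AMS Colloquium Publications {\bf 56}, 2008.

\bibitem[KM]{KM} N. Karpenko, A. Merkurjev, {\it Rost projectors and Steenrod operations}, Doc. Math. {\bf 7} (2002), 481--493.

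\bibitem[Kn]{Kn} M. Knebusch, {\it Generic splitting of quadratic forms I}, Proc. London Math. Soc. {\bf 33} (1976), 65--93.

\bibitem[La]{Lam} T. Y. Lam, {\it Introduction to quadratic forms over fields}, Graduate Studies in Mathematics {\bf 67}, AMS, 2005.

\bibitem[Oh]{Ohm} J. Ohm, {\it The Zariski problem for function fields of quadratic forms}, Proc. Amer. Math. Soc. {\bf 124} (1996), 1679--1685.

\bibitem[On]{Ono} T. Ono, {\it Arithmetic of orthogonal groups}, J. Math. Soc. Japan {\bf 7} (1955), 79--91.

\bibitem[Ro]{Ro} S. Roussey, {\it Isotropie, corps de fonctions et \'equivalences birationnelles}, thesis, Universit\'e de Franche-Comt\'e, 2005.

\bibitem[T1]{T1} B. Totaro, {\it The automorphism group of an affine quadric}, Math. Proc. Cambridge Philos. Soc. {\bf 143} (2007), 1--8.

\bibitem[T2]{T2} B. Totaro, {\it Birational geometry of quadrics in characteristic 2}, J. Algebraic Geom. {\bf 17} (2008), 577--597.

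\bibitem[T3]{T3} B. Totaro, {\it Birational geometry of quadrics}, Bull. Soc. Math. France {\bf 137} (2009), 253--276.

\bibitem[V1]{V1} A. Vishik, {\it Motives of quadrics with applications to the theory of quadratic forms}, Lecture Notes in Math. {\bf 1835}, Springer, 2004, 25--101.

\bibitem[V2]{V2} A. Vishik, {\it Excellent connections in the motives of quadrics}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 44} (2011), 183--195.

\end{thebibliography}

\end{document}
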